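\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sR}{{\mathcal R}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\Ram}{{\rm Ram}}
\newcommand{\ch}{{\rm ch}}

\title[Liouville-type extension]{Liouville-type extension on Fano manifolds of Picard number 1}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
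We prove that a local biholomorphism between Fano manifolds of Picard
number 1 and dimension at least 2 extends to an isomorphism if it matches
their minimal rational curves. This solves Hwang's Liouville-type
extension problem. It also gives the Cartan--Fubini extension theorem for
finite varieties of minimal rational tangents, with no assumption on the
singularities of the curves or on a projective embedding. As an
application, a nonconstant morphism between two deformation equivalent
such manifolds with finite varieties of minimal rational tangents is an
isomorphism.
\end{abstract}

\maketitle

\section{Introduction}

All varieties in this paper are complex. Let $X$ be a Fano manifold of
Picard number 1, and measure degrees of curves by $-K_X$. The rational
curves of least degree through a general point $x$ are the minimal
rational curves. If this degree is $p+2$, their tangent directions form a
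$p$-dimensional variety $\sC_x\subset\BP T_x(X)$, the variety of minimal
rational tangents (VMRT). A guiding principle of the theory of Hwang and
Mok is that $X$ should be determined by the way these curves sit in an
arbitrarily small open set. For local self-maps of $X$, this is the
Liouville-type extension problem, Problem 7.9 in \cite{Hw12} and Problem
1.8 in \cite{HK}. Our main result answers it in general.

\begin{theorem}\label{t.main}
Let $X_1,X_2$ be Fano manifolds of Picard number 1 and dimension
$n\geq2$. Let $\gamma:O_1\to O_2$ be a biholomorphic map between connected
classical open subsets $O_i\subset X_i$. Suppose that $\gamma$ and
$\gamma^{-1}$ send germs of minimal rational curves through general points
to germs of minimal rational curves. Then $\gamma$ extends to an
isomorphism $X_1\to X_2$. If $X_1=X_2$, the hypothesis on $\gamma^{-1}$
can be omitted.
\end{theorem}

For $p>0$ this is essentially due to Hwang and Mok \cite{HM01}. They
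recover a point of a minimal rational curve from the deformations of the
curve that fix the point. When $p=0$ there are no such deformations. This
case was left open in \cite[p.~566]{HM01} and \cite[Question 5]{Hw01}, and
it is the new part of Theorem \ref{t.main}. It can be stated in terms of
the VMRT alone.

\begin{corollary}\label{c.CF}
Let $X_1,X_2$ be Fano manifolds of Picard number 1 and dimension $\geq 2$
whose VMRT's at general points are finite. A biholomorphic map $\gamma$
between connected open subsets with $d\gamma(\sC_x)=\sC_{\gamma(x)}$ for
general $x$ extends to an isomorphism $X_1\to X_2$.
\end{corollary}

Hwang and Kim proved this for double covers of projective space of index
2 \cite[Theorem 1.9]{HK}. Hwang then proved it for submanifolds of $\BP^N$
covered by lines \cite[Theorem 1.1]{Hw17}. For webs of smooth rational
curves of any degree, he showed that $\gamma$ extends to a generically
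finite correspondence \cite[Theorem 1.6]{Hw17}. He also observed that for
an arbitrary such web one cannot do better.

\begin{example}[{\cite[Example 1.7]{Hw17}}]\label{e.cubic}
Take two double covers of a cubic threefold, branched along general
quadric sections. On each of them the inverse images of lines form a family
of minimal rational curves. The two families are locally equivalent, but
the two covers are not isomorphic.
\end{example}

So it matters in Theorem \ref{t.main} that \emph{all} minimal rational
curves are used. A proof has to show that whenever some of these curves
fail to detect a ramified covering, other minimal rational curves exist
which detect it.

Theorem \ref{t.main} has a consequence for morphisms. When $p=0$, let
$N(X)$ be the number of minimal rational curves through a general point.

\begin{theorem}\label{t.map}
Let $f:X_1\to X_2$ be a nonconstant morphism between Fano manifolds of
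Picard number 1 and the same dimension $n\geq 2$. If $X_2$ has $p=0$, then
so does $X_1$, and $N(X_1)>N(X_2)$ unless $f$ is an isomorphism. In
particular, $f$ is an isomorphism if $X_1$ and $X_2$ are deformation
equivalent as Fano manifolds.
\end{theorem}

This contains \cite[Theorem 1.7]{HK}. Self-maps were treated in
\cite{HM03}, and sources covered by lines in \cite[Theorem 1.8]{Hw17}.

\medskip
Here is the plan of the paper. Sections 2 and 3 adapt the continuation
arguments of \cite{HM01} and \cite{Hw17}, allowing singular curves. They
show that the only obstruction to extending $\gamma$ is a local symmetry
which we call a reflection. In Section 4 we attach to a reflection a finite
morphism $X\to Z$, of degree $d\geq2$, under which every general minimal
rational curve is a full inverse image. Section 5 describes the
degenerations of these curves. In Section 6 we apply Bogomolov's inequality
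to a conic bundle and find that $d=2$. In Section 7 we exclude $d=2$ by an
intersection computation on a surface of genus one curves, and we deduce
the theorems.

\section{Minimal rational curves and their webs}

Throughout, $X$ is a Fano manifold of Picard number 1 and dimension
$n\geq2$. It is simply connected, has Picard group $\mathbb Z$, and carries
no nonzero holomorphic form of positive degree.

\begin{notation}\label{n.family}
A \emph{family} is a dominating irreducible component $\sK$ of the space of
minimal rational curves. We write $\pi:\sU\to\sK$ for the universal
$\BP^1$-bundle and $\mu:\sU\to X$ for the evaluation. We replace $\sK$ by a
dense Zariski open subset whenever convenient. The following facts are
standard (\cite[II.3, IV.2]{Ko}, \cite{Hw01}). Rational curves of bounded
degree through a general point are free, so they have degree $\geq2$. A
general member of $\sK$ is immersed, with normal bundle
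$\sO(1)^p\oplus\sO^{n-1-p}$, and $\mu$ is smooth along it. It avoids any
given subvariety of codimension $\geq 2$. It meets any given prime divisor,
and does so transversally at general points.
\end{notation}

\begin{lemma}\label{l.bracket}
The tangent directions of any one family generate $T(X)$ under Lie
brackets at a general point.
\end{lemma}

\begin{proof}
Otherwise they generate a foliation with normal sheaf $N$ of positive rank.
A general member $C$ is tangent to the foliation and avoids its singular
set. The Bott connection gives $\deg N|_C=0$. Hence $\det N$ is trivial,
and the foliation is defined by a holomorphic form on $X$, which is
impossible.
\end{proof}

Suppose $p=0$. Then $n\geq3$ and $\mu$ is \'etale, of degree $\geq 2$ by
Lemma \ref{l.bracket}. Near a general point, the members of all families
form finitely many foliations by curves, with distinct directions. We call
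them the \emph{branches} of the web of $X$. For smooth curves, the next
result is contained in \cite[Section 6]{Hw17}.

\begin{proposition}\label{p.nonint}
If $p=0$, some two branches span a non-integrable plane field.
\end{proposition}

\begin{proof}
Suppose that all pairs are integrable. Call a plane field \emph{rich} if it
contains at least three branches. Let $C$ be a general member of a family
$\sK$ and $i$ its branch. For any other branch $j$, integrability says that
the direction $d\pi(j)$ in $T_{[C]}(\sK)$ is constant along $C$. So the
monodromy of the branches along $C$ preserves each plane spanned by $i$ and
another branch.

Since $X$ is simply connected and $\deg\mu\geq2$, the branches have
nontrivial monodromy around some divisor, and $C$ crosses this divisor.
Thus some loop $\varrho$ in $C$ moves a branch $j$, and $i,j,\varrho j$ lie
in a rich plane.

\emph{Step 1. Every branch lies in at least two rich planes.}
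If not, each branch $j$ of some family lies in exactly one rich plane
$\Pi(j)$. The monodromy $\varrho$ around any prime divisor is realized on a
member of this family, so $\Pi(\varrho j)=\Pi(j)$. Then $\Pi(j)$ is
single-valued on $X$. It is an integrable distribution of rank $2<n$
containing the whole family, against Lemma \ref{l.bracket}.

\emph{Step 2.}
For each rich plane $\Pi\ni i$, choose a local vector field on $\sK$
spanning $d\pi(\Pi)$. Let $\partial_j$ be its lift along the branch
$j\neq i$ of $\Pi$. Let $\Pi'\ni i$ be another rich plane. For $j$ in $\Pi$
and $k$ in $\Pi'$ we have
$[\partial_j,\partial_k]=a\partial_j+b\partial_k$. Projecting to $\sK$
shows that $a,b$ do not depend on $j,k$. Hence
$$[\partial_j-\partial_{j'},\ \partial_k-\partial_{k'}]=0.$$
These differences are vector fields along $C$, so their ratio is constant
on $C$. By Step 1, all the differences, in all rich planes through $i$, are
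constant multiples on $C$ of one multivalued vector field $\xi$.

The loop $\varrho$ multiplies $\xi$ by a constant $\chi$. It therefore
permutes the $\partial_j$ of each rich plane by an affine map with linear
part $\chi$. A nonzero translation cannot preserve a finite set, and
$\varrho$ moves some branch, so $\chi\neq1$. We have shown:
\begin{itemize}
\item[(a)] some loop in $C$ acts nontrivially on the branches of
\emph{every} rich plane through $i$;
\item[(b)] the cross-ratio of four coplanar branches is constant along each
of them, hence on the leaves of their plane.
\end{itemize}

\emph{Step 3.}
Take $j$ and $j'=\varrho j\neq j$. A general leaf of their plane is an
algebraic surface, being swept out by the $j$-curves meeting $C$. Let $S$
be a smooth projective model of it, mapping to $X$ without contracting any
$(-1)$-curve, and let $H$ be the pullback of $-K_X$. The family of leaves
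is generically finite over $X$, so its Jacobian gives an effective divisor
$E\sim K_S+H$.

The curves $C_j,C_{j'}\subset S$ through a general point are distinct
members of one irreducible family. So $C_j$ is nef and $C_j^2>0$. From
$-K_S\cdot C_j\geq2=H\cdot C_j$ we get $E\cdot C_j=0$, so the support of
$E$ is negative definite. If $E\neq0$, some component $e$ has $E\cdot e<0$.
Then $K_S\cdot e<0$, so $e$ is a $(-1)$-curve with
$H\cdot e=E\cdot e+1\leq0$. This contradicts the choice of $S$. Thus
$H=-K_S$.

Now $S$ is uniruled and is not $\BP^2$, so it has a fibration by rational
curves. These have degree 2, so they give a branch $k$ which is
single-valued on $S$. By (b), the monodromy of the branches tangent to $S$
is a finite group of M\"obius transformations. It fixes $k$, so all its
nontrivial elements have the same second fixed point. By (a), applied to
$C_j$ and to $C_{j'}$, this point is both $j$ and $j'$, a contradiction.
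\end{proof}

\begin{definition}\label{d.Psi}
We define a rational map $\Psi$ on $\sU$, over $\sK$. If $p>0$, let
$\Psi(u)$ be the subspace $d\pi(\ker d\mu_u)$ of $T_{\pi(u)}(\sK)$. It
consists of the sections of the normal bundle vanishing at $u$, so $\Psi$
embeds a general fiber of $\pi$. If $p=0$, let $\Psi(u)$ be the $0$-cycle
in $\BP T_{\pi(u)}(\sK)$ formed by the directions $d\pi(j)$ of all the
other branches at $\mu(u)$. Call $\sK$ \emph{good} if $\Psi$ is nonconstant
on a general fiber. A good family always exists, by Proposition
\ref{p.nonint}.
\end{definition}

\section{Continuation of equivalences and reflections}

For large $k$, a general minimal rational curve is determined by its
$k$-jet at a general point (cf. \cite[Section 2]{Hw17}). Let $J^k(X)$ be
the closure of the set of these jets, taken over all families.

\begin{definition}\label{d.equiv}
A local biholomorphism $\gamma$ from $X_1$ to $X_2$ is an
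\emph{equivalence} if it identifies $J^k(X_1)$ with $J^k(X_2)$ for all $k$.
\end{definition}

This property persists under analytic continuation. The map in Theorem
\ref{t.main} is an equivalence. If $X_1=X_2$, one inclusion suffices for
this, since the general fibers of $J^k(X)\to X$ all have pure dimension $p$
and the same number of components.

Given a family $\sK_1$, an equivalence lifts near a general point of
$\sU_1$ over its domain to a local biholomorphism $\gamma_{\sU}$ into some
$\sU_2$. This covers a local biholomorphism $\gamma_{\sK}$ from $\sK_1$ to
$\sK_2$, and
\begin{equation}\label{e.Psi}
\Psi_2\circ\gamma_{\sU}=(\gamma_{\sK})_*\circ\Psi_1 .
\end{equation}
In particular $\sK_2$ is good if $\sK_1$ is. The next proof is a short form
of the arguments in \cite{HM01} and \cite[Theorem 1.3]{Hw17}.

\begin{proposition}\label{p.alg}
An equivalence is given by algebraic functions.
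\end{proposition}

\begin{proof}
Let $\sK_1$ be good. After shrinking $O_1$, choose finitely many algebraic
local sections of $\mu_1$ over $O_1$ whose directions generate $T(O_1)$
under brackets. We may assume that $\gamma_{\sU}$ is defined along them,
where it is an algebraic function of a finite jet of $\gamma$, and that
$\Psi_2$ is an immersion at their images.

Consider connected submanifolds $\Lambda\subset O_1$ which are open in an
algebraic subvariety and on which $\gamma$ and all its derivatives, in
algebraic coordinates, are algebraic functions. Points are examples. Take
$\Lambda$ of maximal dimension. If $\dim\Lambda<n$, the direction of one of
our sections $u$ is transversal to $\Lambda$ somewhere. All derivatives of
$\gamma_{\sU}$ are algebraic on $u(\Lambda)$, so those of $\gamma_{\sK}$
are algebraic on $\pi u(\Lambda)$. Solving (\ref{e.Psi}) for
$\gamma_{\sU}$, we see that its derivatives are algebraic on
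$\pi^{-1}\pi u(\Lambda)$ near $u(\Lambda)$. The image of this set in $X_1$
contradicts the maximality of $\Lambda$.
\end{proof}

From now on we regard an equivalence as a multivalued algebraic map.

\begin{proposition}\label{p.local}
Let $\gamma$ be an equivalence and $D\subset X_1$ a prime divisor. Near a
general point of $D$, each determination of $\gamma$ has the form
$$(s,w)\longmapsto(s^{a/b},w),\qquad s\in\C,\ w\in\C^{n-1},$$
in suitable local coordinates on $X_1$ and $X_2$. Here $a,b$ are coprime
positive integers, $D=\{s=0\}$, and the image of $D$ is open in a divisor
of $X_2$. If $p>0$, then $a=b=1$.
\end{proposition}

\begin{proof}
Take a general member $C$ of a good family $\sK_1$ crossing $D$ at the
point. The algebraic map $\gamma_{\sK}$ attached to the determination is
biholomorphic near $[C]$. Use it to identify a neighborhood of $[C]$ with
an open set in $\sK_2$, and work over this neighborhood. If $p>0$, formula
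(\ref{e.Psi}) extends $\gamma_{\sU}$ biholomorphically along all of $C$,
which proves the claim.

Let $p=0$. Consider the germs of automorphisms of $\sU_i$ over $\sK_i$
which induce equivalences of $X_i$. They preserve $\Psi_i$. So their graphs
fill out certain $n$-dimensional components of $\{\Psi_i(u)=\Psi_i(u')\}$,
and these form, generically, a finite equivalence relation. Its quotient is
a finite morphism of $\BP^1$-bundles $\sU_i\to\sU_i'$.

The continuations of $\gamma_{\sU}$ along $C$ carry one relation to the
other, and any two of them differ by such a germ. So they induce a
bimeromorphic map $\sU_1'\to\sU_2'$. It is an isomorphism near $C$, because
$C$ is general. Let $t$ be a local equation of the image of $D$ in
$\sU_1'=\sU_2'$, and let $w$ be coordinates on $\sK_1$. At the points in
question, $t=s_1^{a_1}$ on $\sU_1$ and $t=s_2^{a_2}$ on $\sU_2$, for
suitable coordinates $(s_i,w)$. Since $\mu_i$ is \'etale, these are
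coordinates on $X_i$.
\end{proof}

\begin{definition}\label{d.refl}
Let $p=0$, and let $x$ be a general point of a prime divisor $D\subset X$.
An \emph{arc} at $x$ is a local branch at $x$ of a general member of a
family. Arcs are transversal to $D$, and every family has one. A
\emph{reflection along $D$} is a germ $\tau\neq{\rm id}$ at $x$ of an
equivalence of $X$ which has finite order, fixes $D$ pointwise, and maps
every arc at $x$ to itself.
\end{definition}

Reflections play the role that pleated webs play in \cite{Hw17}.

\begin{proposition}\label{p.reduce}
If an equivalence does not extend to an isomorphism, then $p=0$ and $X_1$
or $X_2$ has a reflection.
\end{proposition}

\begin{proof}
Suppose that $a=b=1$ always holds in Proposition \ref{p.local}, for both
$\gamma$ and $\gamma^{-1}$. Then both maps are unramified in codimension 1,
so they are rational by simple connectedness. Thus $\gamma$ is an
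isomorphism in codimension 1. It identifies the anticanonical rings and is
biregular.

Otherwise $p=0$, and after exchanging $X_1$ and $X_2$ we may assume $a>1$.
Let $\tau(s,w)=(e^{2\pi i/a}s,w)$. It is a determination of
$\gamma^{-1}\circ\gamma$, hence an equivalence. An arc is a graph $w=w(s)$.
Its image is an arc in $X_2$, so $w$ is also a holomorphic function of
$s^{a/b}$. As $a$ and $b$ are coprime, $w$ is a function of $s^a$. So
$\tau$ preserves the arc.
\end{proof}

Theorem \ref{t.main} is thus reduced to the following statement, whose
proof occupies the rest of the paper.

\begin{theorem}\label{t.norefl}
A Fano manifold of Picard number 1 with $n\geq 2$ and $p=0$ has no
reflection.
\end{theorem}

\section{The quotient defined by a reflection}

From now on $p=0$, and we assume that $\tau$ is a reflection along
$D\subset X$.

\begin{notation}\label{n.model}
A \emph{model} of a family $\sK$ is a smooth projective variety $\Sigma$,
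generically finite over $\sK$, on which the universal curve extends to a
family of stable maps $\pi:U\to\Sigma$, $\mu:U\to X$. Models exist because
the stack of stable maps is proper. We freely replace a model by one
dominating it. The variety $U$ is normal. Each fiber is either $\BP^1$ or
the union of two components of degree 1.

Put $H=-\mu^*K_X$ and $\omega=\omega_{U/\Sigma}$. We often omit $\pi^*$,
and equalities of classes mean $\Q$-linear equivalence. Since $\omega+H$ is
trivial on fibers, $\omega=-H+\lambda$ for a class $\lambda$ on $\Sigma$.
Let $\delta$ be the discriminant divisor of $\pi$ and $\eta=\pi_*(H^2)$.
The class $\eta$ is pulled back from an ample class on the Chow variety, so
it is semiample and big. The formula $\pi_*(\omega^2)=-\delta$ for genus
zero curves gives
\begin{equation}\label{e.delta}
\delta=4\lambda-\eta.
\end{equation}
\end{notation}

\begin{lemma}\label{l.descent}
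Let $\sR\subset U\times_\Sigma U$ be a finite union of subvarieties, each
dominant and generically finite over both factors, whose general germs
induce equivalences of $X$. Then for general $u\in U$, the finite set
$\mu(\sR(u))$ depends only on $\mu(u)$.
\end{lemma}

\begin{proof}
The set is a multivalued algebraic function of $x=\mu(u)$. As $X$ is simply
connected, it suffices to show that this function is unramified along each
prime divisor $E\subset U$ which maps onto a divisor of $X$. If $E$
dominates $\Sigma$, then $\mu$ is generically \'etale along $E$ and this is
clear.

Suppose $E$ lies over a divisor of $\Sigma$. Extend ${\rm ord}_E$ to a
valuation of a component of $\sR$, and restrict it to the second factor. By
Proposition \ref{p.local} the result is centered on a divisor of $X$, hence
on a divisor $E'\subset U$. The fibers of $\pi$ are reduced and
$\pi(E')=\pi(E)$, so local equations of $E$ and $E'$ have the same value.

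The Jacobian divisor of $\mu$ has class $\pi^*(\lambda+K_\Sigma)$, so it is
a pullback from $\Sigma$. Thus $\mu$ has the same ramification index along
$E$ and $E'$. It follows that $a=b=1$ in Proposition \ref{p.local}. So each
point of $\mu(\sR(u))$ is a single-valued function of $x$ near a general
point of $\mu(E)$.
\end{proof}

\begin{proposition}\label{p.quotient}
There is a finite morphism $f:X\to Z$ of degree $d\geq2$ onto a normal
projective variety, whose general fibers are the classes of the equivalence
relation generated by the correspondence $\tau$. A general member $C$ of
any family satisfies $f^{-1}(f(C))=C$.
\end{proposition}

\begin{proof}
Let $\sK$ be a good family. Since $\tau$ preserves the arcs, it lifts to a
germ of automorphism of $\sU$ over $\sK$. The lift preserves $\Psi$, so its
Zariski closure generates a finite equivalence relation $\sR$. By Lemma
\ref{l.descent}, the sets $\mu(\sR(u))$ are, generically, the classes of an
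equivalence relation on $X$. This is the relation generated by $\tau$, and
the class of a general $x$ lies on every member of $\sK$ through $x$. Now
that this relation is known to be finite, the same argument applies to
every family.

Let $F\subset\C(X)$ be the field of invariant functions. Let $P$ be the
polar divisor of a nonconstant $z\in F$. It is ample. A function $g$ lies
in $H^0(X,kP)$ exactly when ${\rm ord}\,g\geq k\min(0,{\rm ord}\,z)$ along
all divisors of $X$. By Proposition \ref{p.local}, the conjugates of $g$
over $F$ satisfy the same bounds. So the ring $\bigoplus_kH^0(X,kP)$ is
integral over its subring $A=\bigoplus_k(H^0(X,kP)\cap F)$. Hence $A$ is
finitely generated, and we take $Z={\rm Proj}\,A$.
\end{proof}

\begin{notation}\label{n.orb}
Fix a family $\sK$ until the end of Section 6. Let $\sU'\to\sK$ be the
family of the normalizations $C'$ of the curves $f(C)$, with maps
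$\mu':\sU'\to Z$ and $\varphi:\sU\to\sU'$. By Proposition \ref{p.quotient},
$\sU$ is the normalization of $X\times_Z\sU'$.

For a prime divisor $B\subset Z$, let $m_B$ be the least common multiple of
the ramification indices $c$ of $\mu'$ along the divisors over $B$ which
dominate $\sK$. Let $R\subset f^{-1}(B)$ be a prime divisor with
ramification index $e$. Since $\mu$ is \'etale, each $c$ divides $e$, and
$\varphi$ has index $e/c$ at the corresponding points. So $m_B$ divides
$e$. Put
$$R^\circ=\sum_R(e/m_B-1)R .$$
Make $C'$ an orbifold by giving order $m_B/c$ to the points of index $c$
over $B$. Then $\varphi:C\to C'$ is a morphism to this orbifold, with
ramification divisor $R^\circ|_C$.

At a general point of $R$, the map $f$ is the quotient by a cyclic inertia
group of order $e$, and the stabilizer of an arc has order $e/c$. So the
elements preserving all arcs of $\sK$ form the subgroup of order $e/m_B$.
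For $R=D$ this subgroup contains $\tau$. In particular $D\leq R^\circ$.
\end{notation}

\begin{proposition}\label{p.orb}
The orbifold $C'$ has at most two cone points, and their orders are
coprime.
\end{proposition}

\begin{proof}
The map $\varphi$ lifts to the universal orbifold cover $C''$ of $C'$. The
fibers of $C\to C''$ do not depend on the lift, so they define a
subrelation of $\sU\times_{\sU'}\sU$. It contains the lift of $\tau$,
because $C\to C''$ has index $e/m_B$ at the points over $D$. But the lift
of $\tau$ generates the whole relation. Hence $C''=C'$. A simply connected
orbifold of genus zero has the stated form.
\end{proof}

\begin{notation}
Let $r_1\geq r_2\geq1$ be the two orders, a missing cone point having order
1. Thus $r_1>r_2$ unless both are 1. Put
$$m=d/2,\qquad k=m/r_1,\qquad l=m/r_2 .$$
Each $r_i$ divides $d$, so $2k$ and $2l$ are integers. The Hurwitz formula
gives $R^\circ=-(k+l-1)K_X$.
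\end{notation}

\section{Degenerate curves}

Choose the model $\Sigma$ so that $\sU'$ extends to a family of stable maps
$\pi':U'\to\Sigma$, $\mu':U'\to Z$, and $\sU$ extends to a family of stable
maps to $X\times U'$ over $\Sigma$. A fiber of $U'$ has at most two
components not contracted in $Z$, so by stability it has no contracted one.
As $f$ is finite, the second family is therefore $U$, and
$\varphi:U\to U'$ is a finite morphism.

We may also assume that each cone point with $r_i>1$ extends to a section
$s_i\subset U'$. Put $\Delta=\sum(1-1/r_i)s_i$ and
$\omega'=\omega_{U'/\Sigma}$. Let $h$ be half the pullback to $U'$ of the
norm of $-K_X$ under $f$. It is nef, has degree 1 on fibers, and satisfies
$$\varphi^*h=mH,\qquad \pi'_*(h^2)=m\eta/2 .$$
Let $\Ram$ be the divisor of $d\varphi:\varphi^*\omega'\to\omega$, and put
$\Ram^\circ=\Ram-\varphi^*\Delta$. These divisors contain no component of a
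fiber, and $\Ram^\circ$ is the horizontal part of $\mu^*R^\circ$.

Let $C_0\to C_0'$ be a fiber of $\varphi$ over $\Sigma$, with $C_0$
reducible. We say that it has \emph{type I} if $C_0'$ is irreducible and
\emph{type II} otherwise.

\begin{lemma}\label{l.types}
\begin{itemize}
\item[(1)] In type I, both components have degree $m$ over $C_0'$.
\item[(2)] We have $\delta=\delta_1+\delta_2$ according to type, with
disjoint supports. The discriminant of $\pi'$ is $d\delta_2$. Neither
$\Ram$ nor $\Delta$ passes through a node of type II.
\item[(3)] Suppose that $f$ is ramified along the image of a component of a
fiber $C_0$. Then $C_0$ is not of type II. It maps with degree 2 onto a
curve $\ell$ of degree 1, and $\varphi$ is invariant under the exchange of
the two sheets. At a general point of $\ell$, the map $f$ has local degree
2.
\item[(4)] $\mu^*R^\circ=\Ram^\circ+\pi^*v$ for an effective divisor $v$
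disjoint from $\delta_2$.
\end{itemize}
\end{lemma}

\begin{proof}
The relation $\varphi^*h=mH$ gives (1). It also shows that in type II each
component has degree $d$ over its image. As $\varphi$ is open, only the
node lies over the node. So $\varphi$ has there the standard form
$(x,y)\mapsto(x^d,y^d)$, from $\{xy=t\}$ to $\{x'y'=t^d\}$. This gives (2).

For $y'\in U'$, the $0$-cycles $\mu_*\varphi^*(y')$ and $f^*(\mu'(y'))$
agree, by continuity. If $y'$ is general in a component of $C_0'$, then
$\varphi^*(y')$ consists of $d$ distinct points. So the local degrees of
$f$ count the coincidences among their images in $X$. Since $C_0$ has
degree 2, this gives (3). In type II all $d$ points lie on one component of
degree 1, so there are no coincidences.

By (3), the vertical divisor $\mu^*R^\circ-\Ram^\circ$ avoids the fibers of
type II. By (1), it has the same degree, hence degree zero, on the two
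components of a fiber of type I. So it is a pullback, which is (4).
\end{proof}

Put $\hat\lambda=\lambda+v$. If $r_1>1$, we will see that $U'$ is a
$\BP^1$-bundle. We then define classes $\alpha,\beta$ on $\Sigma$ by
$$s_1=h-m\beta,\qquad \alpha+\beta=\eta/2 .$$
Thus $m\alpha=h|_{s_1}$. So $\alpha$ is nef, and like $\eta$ it is big on
every subvariety through a general point of $\Sigma$.

\begin{proposition}\label{p.classes}
\begin{itemize}
\item[(1)] If $r_1=1$, then $\hat\lambda=m(\eta+\delta_2)/2$ and
$$4v+\delta_1=(d-1)(\eta+\delta_2).$$
\item[(2)] If $r_1>1$, then $\delta_2=0$, $\hat\lambda=l\alpha+k\beta$, and
\begin{equation}\label{e.orbK}
\varphi^*(\omega'+\Delta)=-k(H-\beta)-l(H-\alpha).
\end{equation}
If also $r_2>1$, then $s_1\cap s_2=\emptyset$, $s_2=h-m\alpha$, and $\beta$
is nef.
\item[(3)] The numbers $m,k,l$ are integers, and $-K_X$ generates
${\rm Pic}(X)$.
\end{itemize}
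\end{proposition}

\begin{proof}
Write $\omega'=-2h+\lambda'$. From $\pi'_*(\omega'^2)=-d\delta_2$ we get
$\lambda'=m(\eta+\delta_2)/2$. By Lemma \ref{l.types}(4),
\begin{equation}\label{e.v}
v=(k+l-1)H-\omega+\varphi^*(\omega'+\Delta).
\end{equation}
If $r_1=1$, this reads $\hat\lambda=\lambda'$. With (\ref{e.delta}) it
gives (1).

Let $r_1>1$. On a fiber of type II, (\ref{e.v}) would force $\Delta$ to
have equal degrees on the two components. This is impossible since
$r_1\neq r_2$. So $\delta_2=0$.

Suppose $r_2>1$ and that $s_1$ meets $s_2$. Take a local branch of a fiber
of $U$ over a common point, with ramification index $e$. Along this branch
$\Ram$ has order at most $e$, while $\varphi^*\Delta$ has order
$e(2-1/r_1-1/r_2)>e$. This contradicts $\Ram^\circ\geq0$. So the sections
are disjoint, whence $s_2=h-m\alpha$ and $m\beta=h|_{s_2}$.

For any $r_2$ we have $\omega'=-(h-m\beta)-(h-m\alpha)$. This gives
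(\ref{e.orbK}), and then (\ref{e.v}) gives $\hat\lambda$. By
(\ref{e.delta}), $4v+\delta_1=(2k-1)\eta+4(l-k)\alpha$.

In both cases $4v+\delta_1\neq0$. By Lemma \ref{l.types}(1) and (3), $d$ is
even and $X$ contains a curve of degree 1. So $-K_X$ generates
${\rm Pic}(X)$, and $k+l$ is an integer because $R^\circ$ is an integral
divisor. One of $r_1,r_2$ is odd, so one of $k,l$ is an integer, and then
both are.
\end{proof}

\begin{notation}\label{n.P}
Locally over $\Sigma\setminus\delta_2$, we can write
$$\varphi=(P_1^{r_1}:P_2^{r_2}),\qquad P_1\in H^0(kH),\quad P_2\in H^0(lH),$$
where $P_1,P_2$ have no common zero and
$\varphi^*s_i=r_i\,{\rm div}(P_i)$ whenever $r_i>1$. To see this for
$r_1>1$, let $P_1$ generate the saturated line subsheaf of $\pi_*\sO(kH)$
which cuts out $\varphi^*s_1/r_1$ on a general fiber. Then
$r_1{\rm div}(P_1)-\varphi^*s_1$ is vertical and has degree zero on all
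components of fibers. So it is a pullback, and it vanishes by saturation.
The same applies to $P_2$.
\end{notation}

The fibers over $v$ are double covers. We need this to hold over the
possibly nonreduced scheme $v$. The integration argument below is modelled
on Reid's proof that nonnormal del Pezzo surfaces are tame in
characteristic zero \cite{Re}.

\begin{lemma}\label{l.j}
The scheme $U_v=\pi^{-1}(v)$ has an involution $j$ over $v$, nontrivial on
every fiber, with $\mu j=\mu$ and $\varphi j=\varphi$. The restrictions of
$P_1,P_2$ to $U_v$ are $j$-invariant.
\end{lemma}

\begin{proof}
The scheme of nontrivial automorphisms of our stable maps is finite and
unramified over $\Sigma$, with at most one point in each fiber. So it is a
closed subscheme of $\Sigma$. To see that it contains $v$, we may restrict
to a disc transversal to $v$ at a general point of a component. Let
$\epsilon$ be an equation of $v$ on the disc, and let $C_0\to\ell$ be the
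central fiber.

At a general point of $\ell$, the map $f$ is the quotient by a local
involution whose fixed divisor is $R^\circ$. Away from finitely many points
of $C_0$, the map $\varphi$ is \'etale, and the exchange of sheets extends
to a local deck transformation $j$ of $\varphi$ covering this involution.
Let $\rho$ be a local equation of $R^\circ$. Since $\epsilon$ divides
$\mu^*\rho$, on $U_v$ we have
$$\mu j=\mu,\qquad j^*(\mu^*\rho/\epsilon)=-\mu^*\rho/\epsilon .$$
We must extend $j$ over the remaining points of $U_v$.

Let $u,u'$ be points exchanged on the normalization of $C_0$. They have the
same images in $X$ and in $U'$. Choose $\rho$ at $\mu(u)$ and a fiber
coordinate $z$ at $\varphi(u)$, vanishing on $s_i$ if $\varphi(u)\in s_i$.
Near $u$, let $t$ be an $r_i$-th root of $\varphi^*z$ if
$\varphi(u)\in s_i$, and let $t=\varphi^*z$ otherwise. The relative
differential $dt$ has divisor $\Ram^\circ$. So
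$$\theta=\epsilon\,dt/\mu^*\rho$$
generates $\omega$ at $u$. Define $t',\theta'$ at $u'$ in the same way.
Then $j^*t'=\zeta t$ and $j^*\theta'=-\zeta\theta$ on $U_v$, for a root of
unity $\zeta$. Comparing poles on the normalization, $u$ is a node if and
only if $u'$ is.

At smooth points, primitives of $\theta$ and $\theta'$ are coordinates on
$U_v$, and in these coordinates $j$ is affine. At a node, integration gives
coordinates $x,y$ with $xy\in\sO_v$ and $\theta=c\,dx/x$, where $c$ is a
unit of $\sO_v$. As $j$ exchanges the two branches, residues show that
$\zeta=1$. Then $j^*y=c'x$ for a unit $c'$ of $\sO_v$, so $j$ is the map
$(x,y)\mapsto(y/c',c'x)$. Thus $j$ extends in both cases. The identity
$\varphi j=\varphi$ holds on all of $U_v$, which has no embedded points.

Finally, $j$ has a fixed point $u$ on each fiber. At $u$ it acts trivially
on the fibers of $H$ and of $\varphi^*\sO(1)$. So $P_i^{r_i}$ is invariant,
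and $j$ multiplies $P_i$ by an $r_i$-th root of unity. This root is 1 if
$P_i(u)\neq0$. If $P_i(u)=0$ and $r_i>1$, it is the number $\zeta$ above,
with $t'=t$. Since $j$ acts by $-1$ on the fiber of $\omega$ at $u$, we
have $\zeta=1$.
\end{proof}

\begin{lemma}\label{l.test}
If $r_1>1$, there is a complete curve $T$ through a general point of
$\Sigma$ with $\alpha\cdot T\geq\beta\cdot T$.
\end{lemma}

\begin{proof}
Let $C$ be the normalization of a general member of $\sK$. Let $T$ be the
normalization of a component of $C\times_XU$ which dominates $C$ and
belongs to a branch other than that of $C$. It avoids the nodes of the
fibers and meets $\Ram^\circ$ only at general points. The nonzero map
$$\omega^{-1}|_T\to\mu^*T(X)|_T\to N_{C/X}|_T=\sO_T^{\,n-1}$$
vanishes on $\Ram^\circ|_T$. Indeed, at a point over a component $R$ of
$R^\circ$, choose coordinates in which $f(s,w)=(s^e,w)$. By Notation
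\ref{n.orb}, both arcs are graphs of functions of $s^{e/m_B}$, so their
slopes agree modulo $s^{e/m_B-1}$.

Hence $\varphi^*(\omega'+\Delta)\cdot T=(\omega-\Ram^\circ)\cdot T\geq0$.
Also $(H-\beta)\cdot T\geq0$, because $m(H-\beta)=\varphi^*s_1$. By
(\ref{e.orbK}) we get $\alpha\cdot T\geq H\cdot T\geq\beta\cdot T$. The
image of $T$ in $\Sigma$ is the required curve.
\end{proof}

\section{Conic bundles and the degree of the quotient}

We use Bogomolov's theorem in the following form
\cite[Theorem 7.3.3]{HL}. Let $F$ be a torsion-free sheaf of rank $r$ on a
smooth projective surface, with $2\ch_2(F)>c_1(F)^2/r$. Then $F$ is not
slope semistable for any nef and big class.

\begin{notation}\label{n.conic}
In the next two lemmas, $S$ is a smooth projective surface and $W$ is a
vector bundle of rank 3 on $S$. Let $\pi:\BP(W)\to S$ be the bundle of its
one-dimensional quotients, with tautological class $H$. Let
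$Q\subset\BP(W)$ be a prime divisor of class $2H+L$ on which $H$ is nef.
Put $\eta=\pi_*(H^2\cdot Q)$, $H_3=H^3\cdot Q$ and $G=-c_1(W)$. Computing
with Segre classes gives
\begin{equation}\label{e.chern}
L=\eta+2G,\qquad 2\ch_2(W)=H_3+G\eta+G^2 .
\end{equation}
We assume that $L$ is nef and big. A \emph{negative quotient} of $W$ is a
torsion-free quotient of rank one and negative $L$-degree.
\end{notation}

\begin{lemma}\label{l.center}
A negative quotient defines a section of $\BP(W)$ disjoint from $Q$.
\end{lemma}

\begin{proof}
Write the quotient as $I\otimes M$, with $I$ an ideal of finite colength.
It defines a rational section of $\BP(W)$. This section is not contained in
$Q$, since otherwise $M$ would have nonnegative degree on all ample curves.
So the equation of $Q$ gives an effective divisor $\Gamma\in|2M+L|$.

Over each component $\Gamma_i$ the section lies in $Q$, and its $H$-degree
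is at most $M\Gamma_i$. Hence $M\Gamma\geq0$, that is,
$\Gamma^2\geq L\Gamma\geq0$. By the Hodge index theorem,
$$(L\Gamma)^2\geq L^2\,\Gamma^2\geq L^2\,(L\Gamma).$$
Since $L\Gamma<L^2$, we get $L\Gamma=0$. Together with $\Gamma^2\geq 0$
this forces $\Gamma=0$. So the equation of $Q$ vanishes nowhere on the
section, and in particular $I=\sO_S$.
\end{proof}

\begin{lemma}\label{l.unstable}
If $G$ is nef, $\eta$ is nef and big, and $H_3>0$, then $W$ has a negative
quotient.
\end{lemma}

\begin{proof}
Suppose not. By (\ref{e.chern}), $W$ is $L$-unstable, and its $L$-degree is
$\leq0$. A saturated destabilizing subsheaf of rank 2 would give a negative
quotient. So there is a saturated line bundle $M\subset W$ with $ML>-GL/3$.
The sheaf $W/M$ has negative degree and no negative quotient, so it is
semistable. Thus $2\ch_2(W)\leq M^2+(G+M)^2/2$.

The class $H-M$ is effective on $Q$. Intersecting it with $H^2$, $H\eta$
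and $HG$ gives
$$M\eta\leq H_3,\qquad 2M\eta\leq\eta^2,\qquad 2MG\leq G\eta .$$
The last inequality and (\ref{e.chern}) yield
\begin{equation}\label{e.M}
3M^2\geq2H_3+G\eta+G^2>0 .
\end{equation}
If $ML>0$, then $M\eta>0$ as well, and the Hodge index theorem gives
$M^2\leq(M\eta)^2/\eta^2\leq H_3/2$. If $ML\leq0$, then, since
$2GL\leq L^2$,
$$M^2\leq\frac{(GL)^2}{9L^2}\leq\frac{GL}{18}=\frac{G\eta+2G^2}{18}.$$
Both bounds contradict (\ref{e.M}).
\end{proof}

\begin{proposition}\label{p.two}
The morphism $f:X\to Z$ has degree $d=2$.
\end{proposition}

\begin{proof}
Suppose $d>2$. Then $m\geq2$ by Proposition \ref{p.classes}(3).

\emph{Step 1. We have $n\geq4$.}
A section of $-K_X$ vanishes on a member $C\ni x$ of $\sK$ exactly when it
vanishes at the $d>2$ points of $f^{-1}(f(x))$. So the space of such
sections depends only on $x$, and it is constant along members of $\sK$. By
Lemma \ref{l.bracket} it is constant, hence zero. Thus $h^0(-K_X)\leq3$.
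But a Fano threefold has $h^0(-K_X)=(-K_X)^3/2+3>3$.

\emph{Step 2. Choice of a surface and a curve.}
We choose a smooth projective surface $S$, mapping generically finitely to
its image in $\Sigma\setminus\delta_2$, and a curve $T\subset S$ whose
image is a curve through a general point of $\Sigma$.

If $r_1>1$, then $\delta_2=0$, and we take $T$ over the curve of Lemma
\ref{l.test}. If $r_1=1$, the big class $\eta+\delta_2$ is represented by
an effective divisor disjoint from $\delta_2$, by Proposition
\ref{p.classes}(1). So it is semiample, and its morphism sends $\delta_2$
to a finite set. Since $\dim\Sigma\geq3$, a general complete intersection
surface for this class avoids $\delta_2$. We take it as $S$, with $T$ a
general ample curve.

On $S$ the class $\eta$ is nef and big. Also $H^3>0$ on $U_S$, because
$\mu$ is \'etale along a general fiber.

\emph{Step 3. A double cover.}
Over $S$, the fibers of $U$ are plane conics in $\BP(\pi_*\sO(H))$.
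Adjunction and (\ref{e.chern}) give $c_1(\pi_*\sO(H))=\eta-\lambda$. Over
$v$, the involution $j$ splits $\pi_*\sO(H)$ into an invariant part of rank
2, which generates $H$, and an anti-invariant line bundle. Let
$W\subset\pi_*\sO(H)$ consist of the sections which are $j$-invariant on
$U_v$. It is locally free and generates $H$, so it maps $U_S$ birationally
onto a divisor $Q\subset\BP(W)$. We are in the setting of Notation
\ref{n.conic}, with the same $\eta$ and with
$$G=\hat\lambda-\eta,\qquad L=2\hat\lambda-\eta .$$
We claim that $L$ is nef and big and that $W$ has a negative quotient.

If $r_1=1$, then $G=(m-2)\eta/2$. If $r_1>1$ and $k\geq2$, then
$G=(k-2)\eta/2+(l-k)\alpha$. In both cases $G$ is nef, and Lemma
\ref{l.unstable} applies.

There remains the case $k=1<l$, in which $L=2(l-1)\alpha$ is nef and big.
By Lemma \ref{l.j}, $P_1$ spans a line subbundle of $W$, of class $\beta$.
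Let $F$ be the quotient. From $(H-\alpha)(H-\beta)=0$ we get
$H_3=2(\alpha^2+\alpha\beta+\beta^2)$. Then (\ref{e.chern}) gives
$$c_1(F)=(2-l)\alpha,\qquad 2\ch_2(F)=\bigl(1+(l-1)^2\bigr)\alpha^2 .$$
So $4\ch_2(F)-c_1(F)^2=l^2\alpha^2>0$. Thus $F$ is unstable of degree
$\leq0$, and the claim follows.

By Lemma \ref{l.center}, we may project $Q$ from a section disjoint from
it. Over the normalization of $T$, this gives a finite double cover
$\kappa:U_T\to Y$ of a ruled surface, with $H=\kappa^*\sO_Y(1)$. Let
$\iota$ be its involution. By the definition of $W$, $\iota$ agrees with
$j$ on $U_v$.

\emph{Step 4. We have $\varphi\iota=\varphi$.}
In this step we identify classes on $T$ with their degrees. The
ramification divisor $\xi$ of $\kappa$ has class $H+\lambda-\eta/2$, so
$H\cdot(\xi+\pi^*v)=2\hat\lambda$. Consider a section of $cH-b$, where $b$
is a class on $T$, and suppose that it is $j$-invariant on $U_v$. Its
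$\iota$-odd part vanishes on $\xi+\pi^*v$. If this odd part is nonzero, the
residual divisor is effective, so
\begin{equation}\label{e.odd}
c\eta-2b-2\hat\lambda\geq0 .
\end{equation}
The inequality is strict if $c>1$. Indeed, the residual divisor then has a
horizontal component, and $\mu$ contracts no horizontal curve of $U_T$.

Let $r_1=1$. Then $P_1\,\iota^*P_2-P_2\,\iota^*P_1$ is a global odd section
of $2mH-m\eta/2$ which vanishes on $U_v$. For this section the left side of
(\ref{e.odd}) is $0$. So the section is zero, as required.

Let $r_1>1$. Then $P_1$ is a global section of $k(H-\beta)$, and the left
side of (\ref{e.odd}) is $-2((l-k)\alpha+k\beta)$. This is negative: either
$r_2>1$ and $\beta\geq0$, or $r_2=1$, $l\geq2k$ and $\alpha+\beta>0$. So
$P_1$ is even. Now $P_2$ is a section of $l(H-\alpha)$, defined up to
adding multiples of $P_1^{r_1}$ when $r_2=1$. So its odd part is globally
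defined. For it, the left side of (\ref{e.odd}) is $2((l-k)\beta-l\alpha)$.
This is negative, because $\alpha\geq\beta$ and $\alpha>0$ on $T$. So $P_2$
is even too.

\emph{Step 5. The contradiction.}
We now have $\varphi=g\circ\kappa$, where $g:Y\to U_T'$ is a finite
morphism of degree $m\geq2$ between ruled surfaces. The fiberwise deck
transformations of $\varphi$ form a finite \'etale scheme over a dense open
subset of $\Sigma$, which $T$ meets. So $\iota$ spreads out over a model.
By Lemma \ref{l.descent}, it covers a birational involution $\sigma$ of $X$
over $Z$. This is an automorphism, since $f$ is finite. As $d>2$ and $\tau$
generates the fibers of $f$, we have $\sigma\neq\tau$.

We claim that $\mu^*D$ on $U_T$ lies over the ramification divisor of $g$.
Suppose first that it contains a component of a fiber. This fiber lies over
$v$, so $\sigma$ fixes its image $\ell$ pointwise. At a general point of
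$\ell$, the map $f$ has local degree 2. So $\sigma$ generates the inertia
group of $D$, and $\sigma=\tau$, which is false. Thus $\mu^*D$ is
horizontal. At its general points the index of $\varphi$ is divisible by
the order of $\tau$. If this order is at least 3, then $g$ must ramify. If
it is 2, then $\sigma$ does not fix $D$ pointwise, since $\sigma\neq\tau$.
So $\kappa$ is unramified there, and again $g$ ramifies. This proves the
claim.

After a finite base change, the ramification divisor of $g$ is
$\sum(e_i-1)F_i$ for distinct sections $F_i$. The relative canonical
classes of both ruled surfaces have square zero, so this divisor is
numerically $-(m-1)K_{Y/T}$. Hence $\sum(e_i-1)F_i^2=0$, and we may assume
$F_1^2\leq0$. Then
$$\sum_{i\neq1}(e_i-1)F_i\cdot F_1=(m-e_1)F_1^2\leq0 .$$
So $F_1$ is disjoint from the other $F_i$, and the claim gives
$\mu^*D\cdot\kappa^*F_1\leq0$. This is absurd, since $D$ is ample and $\mu$
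contracts no horizontal curve.
\end{proof}

\section{Involutions and proofs of the theorems}

By Proposition \ref{p.two}, $\tau$ is the germ of an involution $\sigma$ of
$X$ fixing $D$. By Proposition \ref{p.quotient}, $\sigma$ preserves a
general member $C$ of every family. The number $D\cdot C$ is even by
Proposition \ref{p.classes}(3). So the points over $D$ on the normalization
of $C$ are exactly the two fixed points of $\sigma$. This is the situation
of Example \ref{e.cubic}, except that it now holds for all families at
once. The next proposition completes the proof of Theorem \ref{t.norefl}.

\begin{proposition}\label{p.involution}
No such involution exists.
\end{proposition}

\begin{proof}
Fix a general point $x\in X$. Any two distinct minimal rational curves
$C_1,C_2$ through $x$ also pass through $\sigma x$. Glue their
normalizations at these two points. This gives an unramified equivariant
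map $\Gamma_0\to X$ of genus one and degree 4. We call it a
\emph{crossing}.

\emph{Step 1. Deformations of a crossing.}
The involution acts trivially on each family, hence on the sections of the
trivial normal bundle of $C_i$. So the normal bundle of $\Gamma_0$ descends
to a bundle $N'$ on $\Gamma_0/\sigma$, a union of two smooth rational
curves meeting in one point. On each component, $N'$ contains $\sO^{n-1}$
with colength one. Hence $N'$ is globally generated, $H^1(N')=0$ and
$h^0(N')=n+1$. So the equivariant deformations of $\Gamma_0\to X$ form a
smooth germ of dimension $n+1$, on which the smoothing parameter $\epsilon$
of the nodes is a coordinate.

Identify the quotient curves with
$\{u_1u_2=\epsilon\}\subset\BP^1\times\BP^1$. Near the node over $x$, the
universal curve is smooth. The locus of nodes $\{u_1=u_2=0\}$ maps locally
isomorphically to $X$, because $C_1$ and $C_2$ move with $x$. So the pairs
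$(\Gamma,o)$, consisting of an equivariant deformation and a point
$o\in\Gamma$ near the node and over $x$, form a smooth surface germ. It has
coordinates $a_i=u_i(o)$.

\emph{Step 2. A complete surface.}
Choose one crossing. On each $(\Gamma,o)$ also mark the point $\iota(o)$,
where $\iota$ is the involution of $\Gamma$. Take the Zariski closure of
the resulting germ in the space of two-pointed stable maps of genus one to
$X$. Let $M$ be a smooth projective surface, generically finite over this
closure, which carries the corresponding family $\Gamma\to M$. The
involution $\iota$ extends to the family, since schemes of isomorphisms of
stable maps are finite. The quotient $\Gamma'=\Gamma/\iota$ is a family of
nodal curves of genus zero. On a general fiber $\iota$ has four fixed
points, and they map to $D$.

Let $\psi$ be the cotangent line bundle along the section $o$. Contract the
components of the fibers of $\Gamma'$ which miss the image of $o$. We get a
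$\BP^1$-bundle over $M$, with this image as section at infinity. The
closure of the branch points avoids that section, because $x\notin D$. So,
in an affine coordinate $t$ centered at their mean, it is defined by a
quartic
$$b(t)=t^4+b_2t^2+b_3t+b_4,\qquad b_i\in H^0(M,i\psi).$$
Let $\Xi\subset M$ be the common zero set of $b_3$ and $b_2^2-4b_4$. This
is the locus where $b$ is a square. Equivalently, it is the locus where the
component $\Gamma_o$ of the fiber containing $o$ is not $\iota$-invariant.
In that case $\Gamma_o$ is rational.

\emph{Step 3. The set $\Xi$ consists of the crossings, marked at the nodes
and stabilized.}
Such curves clearly lie in $\Xi$. For the converse, note first that no
fiber of $\Gamma$ maps to $X$ through the normalization of a minimal
rational curve through $x$. If one did, all nearby fibers would lift to
fibers of $\sU\to\sK$, since $\mu$ is \'etale. Then every fiber would map
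into one minimal rational curve, which is false for a crossing. Now take a
point of $\Xi$.

Suppose that $\Gamma_o$ is not contracted. It has degree $\geq2$, and so
does $\iota\Gamma_o$. Hence both are normalizations of one minimal rational
curve $C\ni x$, and all other components are contracted. The two components
can be joined, directly or through contracted components, only over roots
of $b$. These points map to $D$, so they are fixed by $\sigma$ on the
normalization of $C$. Thus the two lifts to the normalization agree there,
and the fiber factors through it. We have just excluded this.

So $\Gamma_o$ is contracted. Let $\Omega$ be the connected component of the
inverse image of $x$ containing $o$. It is disjoint from $\iota\Omega$, so
it maps isomorphically to a subtree of the fiber of $\Gamma'$. By
stability, this subtree meets at least two distinct noncontracted
components. If one of them had reducible inverse image, that inverse image
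would consist of two rational curves, through $x$ and $\sigma x$, and would
already have degree 4. So their inverse images are irreducible, and each
joins $\Omega$ to $\iota\Omega$. This creates a cycle, so all components
are rational. Hence there are exactly two noncontracted components, each of
degree 2, and by stability $\Omega$ is irreducible. The two components have
distinct images, by the first remark. The fiber is therefore a marked
crossing.

\emph{Step 4. Two ideals.}
We compute on the germ of Step 1, at any crossing. The derivative of the
map to $X$ at $o$ gives $n$ global sections of $\psi$. With respect to the
vector field $u_1\partial_{u_1}-u_2\partial_{u_2}$, this derivative is
$a_1v_1-a_2v_2+O(|a|^2)$, where $v_i$ spans $T_x(C_i)$. As $v_1,v_2$ are
independent, these sections generate the ideal $(a_1,a_2)$.

Next use the coordinate $w=u_1/a_1=a_2/u_2$, in which $o$ is the point
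$w=1$. Two branch points are given by $1/w=a_1c_1^{\pm}$ and the other two
by $w=a_2c_2^{\pm}$, where the $c_i^\pm$ are holomorphic and
$c_i^+\neq c_i^-$. The discriminants of the two pairs are $a_1^2$ and
$a_2^2$, up to units. Near a quartic with two distinct double roots, these
two discriminants generate the ideal of the smooth locus of squares. So
$b_3$ and $b_2^2-4b_4$ generate the ideal $(a_1^2,a_2^2)$.

\emph{Step 5. The contradiction.}
After blowing up $M$, the ideals $(a_1,a_2)$ at the crossings pull back to
$\sO(-E)$, for a divisor $E\neq0$ with support $\Xi$. It is contracted in
the moduli space, so $\psi\cdot E=0$ and $E^2<0$. By Steps 3 and 4, the
classes $3\psi-2E$ and $4\psi-2E$ have sections with no common zero. So
$\psi$ is nef and $(3\psi-2E)(4\psi-2E)=0$, that is,
$$3\psi^2=-E^2 .$$
On the other hand, the derivative gives a linear system in $|\psi-E|$ with
no base point on $E$. Its moving part $A$ is nef and has $A\cdot E=-E^2$.
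Therefore
$$\psi^2\geq\psi\cdot A\geq E\cdot A=-E^2 .$$
Since $E^2<0$, the two displayed relations are incompatible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main} and Corollary \ref{c.CF}]
The map in Theorem \ref{t.main} is an equivalence, as noted after
Definition \ref{d.equiv}. It extends to an isomorphism by Proposition
\ref{p.reduce} and Theorem \ref{t.norefl}. When the VMRT is finite, the
minimal rational curves near a general point are the integral curves of the
finitely many line fields which it defines. So Corollary \ref{c.CF}
follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.map}]
The morphism $f$ is finite and surjective. Let $\sK$ be a family on $X_2$.
As in \cite[Proposition 6]{HM03}, the variety $X_1\times_{X_2}\sU$ is
\'etale over $X_1$. So the components of its general fibers over $\sK$ are
smooth curves, immersed in $X_1$ with trivial normal bundle. Such a curve
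of genus $g$ has degree $2-2g>0$. It is therefore a minimal rational curve
of degree 2.

Thus $X_1$ has $p=0$, and a local inverse of $f$ carries the web of $X_2$
into the web of $X_1$. Hence $N(X_1)\geq N(X_2)$. If equality holds, a
general germ of $f$ is an equivalence, and $f$ is an isomorphism by Theorem
\ref{t.main}.

Finally, every genus zero stable map of degree 2 through a general point is
irreducible and free, and the evaluation map is \'etale at it. By
properness of the space of stable maps, $N$ is locally constant in a smooth
family of Fano manifolds. This gives the last assertion.
\end{proof}

\begin{thebibliography}{HM03}

\bibitem[HL]{HL} D. Huybrechts and M. Lehn, \emph{The geometry of moduli
spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem[Hw01]{Hw01} J.-M. Hwang, Geometry of minimal rational curves on
Fano manifolds, ICTP Lect. Notes 6 (2001), 335--393.

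\bibitem[Hw12]{Hw12} J.-M. Hwang, Geometry of varieties of minimal rational
tangents, in \emph{Current developments in algebraic geometry}, MSRI Publ.
59, Cambridge University Press, 2012.

\bibitem[Hw17]{Hw17} J.-M. Hwang, Geometry of webs of algebraic curves,
Duke Math. J. 166 (2017), 495--536; arXiv:1605.05018.

\bibitem[HK]{HK} J.-M. Hwang and H. Kim, Varieties of minimal rational
tangents on double covers of projective space, Math. Z. 275 (2013),
109--125.

\bibitem[HM01]{HM01} J.-M. Hwang and N. Mok, Cartan--Fubini type extension
of holomorphic maps for Fano manifolds of Picard number 1, J. Math. Pures
Appl. 80 (2001), 563--575.

\bibitem[HM03]{HM03} J.-M. Hwang and N. Mok, Finite morphisms onto Fano
manifolds of Picard number 1 which have rational curves with trivial normal
bundles, J. Algebraic Geom. 12 (2003), 627--651.

\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Rational curves on algebraic
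varieties}, Springer, 1996.

\bibitem[Re]{Re} M. Reid, Nonnormal del Pezzo surfaces, Publ. Res. Inst.
Math. Sci. 30 (1994), 695--727.

\end{thebibliography}

\end{document}
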